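# Collapse of a Complex Scalar Field from Smooth Data to a Naked Singularity and Exactly Flat Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that a massless complex scalar field in 3+1 dimensions can collapse from smooth, asymptotically flat data to a naked point singularity, radiate all of its mass in finite time, and leave exactly flat spacetime behind. Hirschmann and Eardley proposed this endstate on numerical evidence, but their solution was later found to be only nearly flat. Here the endstate is attained exactly, by a cascade of self-similar episodes whose surface gravities tend to zero. The proof is analytic and uses no numerical work.

## I. Introduction

Choptuik [1] discovered that a scalar field tuned to the threshold of black hole formation echoes down to arbitrarily small scales, and ends in a singularity visible from infinity. One would like to know what such a collapse leaves behind.

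Hirschmann and Eardley [2] studied this question for a complex field, in solutions that change by a phase under rescaling. They found numerically a solution that is regular at the axis and across the past light cone of the singular point. Its mass aspect appeared to vanish on the future light cone, to about one part in $10^6$. They concluded that the collapse ends in an outgoing pulse with flat space inside. Later numerical work showed that this cone is nearly but not exactly flat, as is the corresponding cone in Choptuik's solution [3,4].

Exact results have supplied separate parts of this picture. The Roberts solution [5] has flat regions, but the gradient of its field jumps at the past cone. Christodoulou [6] constructed naked singularities from data with $\phi\in C^{1,\alpha}$, and the extensions by Singh [7] and Zheng [8] also have limited smoothness. Reiterer and Trubowitz [9] proved by computer that Choptuik's solution exists up to and slightly beyond the past cone. Cicortas and Kehle [10] constructed smooth exterior regions, without an interior. None of these combines smooth data with a flat endstate.

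Here we obtain the whole picture. Let $r$ be the area radius and $m$ the Hawking mass, and let $u$ label outgoing light cones by proper time on the axis.

**Theorem.** *The equations $R_{\mu\nu}=2\,\mathrm{Re}(\partial_\mu\phi^*\partial_\nu\phi)$, $\Box\phi=0$ have a smooth, spherically symmetric solution on $-2\le u<0$, $r\ge0$, with the following properties.*

1. *On the initial cone $u=-2$, the function $h=\partial_r(r\phi)$ is $C^\infty$, vanishes near $r=0$, and obeys $\partial_r^kh=O(r^{-3-k})$ for all $k$.*
2. *Everywhere $2m<r$. The scalar curvature on the axis is unbounded as $u\to0$. Exactly one ingoing light cone has $r\to0$ as $u\to0$.*
3. *The cone $u=0$ is reached at a finite Bondi time, say $U=0$, so future null infinity is incomplete. The Bondi mass obeys $M\le C_\epsilon|U|^{1-\epsilon}$ for every $\epsilon>0$.*
4. *Adjoin Minkowski space, with $\phi=0$, for $U\ge0$. In the coordinates $(U,r)$ the metric and $\phi$ are then continuous except at $(0,0)$. Away from that point they are locally uniform limits of smooth, nonsingular solutions that are exactly flat for $U\ge0$. The data of these solutions converge in $C^\infty_{\rm loc}$ to those in (1).*

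The method is to prescribe $\phi$ on the axis and integrate outward in $r$. Setting $\phi=0$ there after time zero makes the future flat. The difficulty is to make the initial data smooth.

For this we use an observation from [2,6]: the smaller the surface gravity $\kappa$ of the past cone, the smoother the field is across it. We join long pieces of the self-similar fields of [2], with $\kappa\to0$. A flux inequality, Lemma 2, controls the joins without any stability analysis. The variable $h$ and the reduced equations are Christodoulou's [11]. Solving backward from a sequence of truncated problems was used for naked singularities in [7].

## II. Field Equations

In double null coordinates, with $r_u<0<r_v$, write
$$ds^2=-4(1+q)|r_u|r_v\,du\,dv+r^2d\Omega^2,\qquad 1+q=(1-2m/r)^{-1}.\tag{1}$$
The function $q$ is called $u$ in [2]. Put
$$\rho=\ln r,\qquad D_+=\rho_v^{-1}\partial_v,\qquad D_-=\rho_u^{-1}\partial_u .$$
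Thus $D_+$ is $d/d\rho$ along an outgoing ray, and $D_-$ is $d/d\rho$ along an ingoing ray traced into the past. With $\alpha=D_-\phi$, $\beta=D_+\phi$ and $h=\phi+\beta$, the field equations are
$$D_-\ln r_v=D_+\ln|r_u|=q,\tag{2a}$$
$$D_-h=q(\phi-h),\tag{2b}$$
$$D_+\ln(1+q)=|\beta|^2-q,\tag{2c}$$
$$D_-\ln(1+q)=|\alpha|^2-q.\tag{2d}$$
Equations (2a,b) imply
$$\begin{gathered}D_-\beta=-q\beta-\alpha,\qquad D_+\alpha=-q\alpha-\beta,\\ D_-\rho_v=(q-1)\rho_v,\qquad [D_-,D_+]=(1-q)(D_+-D_-).\end{gathered}\tag{3}$$
On the axis $u=v=t$ we impose
$$r=q=0,\qquad r_v=-r_u=\tfrac12,\qquad \phi=f(t),\tag{4}$$
so that $t$ is proper time. Equation (2c) gives $m\ge0$, and then (2a) gives $r\ge(v-u)/2$.

We also use Bondi coordinates $(u,r)$. Let a bar denote the mean over $[0,r]$ at fixed $u$, and let $G=\exp\int_0^r|\beta|^2d\rho$. Then $\phi=\bar h$ and $2|r_u|=\bar G=G/(1+q)$, and
$$\begin{gathered}ds^2=-G\bar G\,du^2-2G\,du\,dr+r^2d\Omega^2,\\ 2\partial_uh=\bar G\,\partial_rh+(G-\bar G)(h-\phi)/r.\end{gathered}\tag{5}$$

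**Lemma 1.** *A smooth $f$ on an interval $I$ determines a unique smooth solution of (2), (4) for all $u\le v$ in $I$. Its value at $(u,v)$ depends only on $f|_{[u,v]}$. For compact $I$, bounded sets of $f$ in $C^\infty$ give bounded sets of solutions in $C^\infty$.*

The proof is in Appendix A. It rests on the two a priori estimates that follow.

Define
$$Z=|h|^2,\qquad S=|\phi|^2+\ln(1+q).$$
From (2b,c),
$$\begin{aligned}D_+S&=Z-S-[q-\ln(1+q)],\\ D_-Z&=q(S-Z)-q\ln(1+q)-q|\beta|^2.\end{aligned}\tag{6}$$
The first equation gives
$$rS\le\int_0^rZ\,dr.\tag{7}$$
By (2b), $h(u,v)$ is a convex combination of $f(v)$, with positive weight, and of values of $\phi$ along the ingoing ray. Each value of $\phi$ is itself a mean of $h$. So the maximum of $|h|$ on a triangle based on the axis cannot exceed that of $|f|$, and
$$Z(u,v),\ S(u,v)\le\sup_{[u,v]}|f|^2.\tag{8}$$

**Lemma 2.** *Let $A=e^{4Z}$ and $B=e^{4S}$, and put $J_+=A\,\partial_v\sqrt r$ and $J_-=-B\,\partial_u\sqrt r$. Then $\partial_vJ_-\le\partial_uJ_+$.*

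*Proof.* By (2a), $\partial_vJ_--\partial_uJ_+$ is a positive multiple of
$$W=D_-A+D_+B+(q-\tfrac12)(A+B).$$
Let $d=\ln(A/B)$. Since $\ln x\le x/e$, we have $Bd\le A/e$ and $-Ad\le B/e$. Equation (6) therefore gives
$$W\le A\left[\tfrac1e+q-4q\ln(1+q)-\tfrac12\right]+B\left[4\ln(1+q)-(3-\tfrac1e)q-\tfrac12\right].$$
The first bracket is negative, because $q-4q\ln(1+q)\le q(1-3q)/(1+q)\le\frac1{12}$. The second is negative, because $4\ln(1+q)-\frac52q\le4\ln\frac85-\frac32<0.39$. ∎

We use Lemma 2 in integrated form. The flux through an outgoing segment is $\int A\,d\sqrt r$, and the flux through an ingoing segment is $\int B\,d\sqrt r$. The flux leaving a region toward larger $r$ is at most the flux entering it.

## III. Continuous Self-Similarity

The axis profile $f=P(-t)^{i\omega}$, $t<0$, generates the self-similar fields of [2]. We need them only inside the past cone, so no eigenvalue condition arises.

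**Lemma 3.** *Let $0<\kappa\le\frac15$, $\omega=\kappa^2/5$ and $\omega P=\sqrt{1-\kappa}$. Then $q\le1-\kappa$ and $|\alpha|\le2$ for $u\le v<0$. There is an $R\ge1$ such that $q\ge1-2\kappa$ whenever $|u|\ge R|v|$.*

*Proof.* By uniqueness, scaling $(u,v)$ by $c$ multiplies $r$ by $c$ and $\phi$ by $c^{i\omega}$. With $w=|v|\rho_v$, the generator of this scaling is $(1+w)D_--wD_+$. Applying it to $\phi$ and to $\ln(1+q)$ gives
$$(1+w)\alpha-w\beta=i\omega\phi,\qquad q=(1+w)|\alpha|^2-w|\beta|^2.$$
Hence
$$q=\omega^2|\phi|^2-\frac{w}{1+w}|\beta-i\omega\phi|^2=\omega^2|\phi|^2-\frac{1+w}{w}|\alpha-i\omega\phi|^2.\tag{9}$$
By (8), $|\phi|\le P$. So $q\le1-\kappa$ and $|\alpha-i\omega\phi|\le\min(1,\sqrt w)$, which gives $|\alpha|\le2$.

Follow an ingoing ray backward from the axis. Since $D_-\ln w=q-1\le-\kappa$, the function $w$ decreases from $\infty$ to $0$. By (3),
$$D_-(w\beta)=-\frac{(1+2w)\,w\beta+i\omega\phi\,w}{1+w}.$$
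As $w\beta$ is bounded at the axis, it follows that $|w\beta|\le\frac12$.

The term $i\omega\phi$ in $\alpha$ does not change $|\phi|$. Thus $D_-|\phi|\ge-\min(1/(2w),\sqrt w)$, and
$$|\phi|\ge P-\frac1\kappa\int_0^\infty\min\Big(\frac1{2w},\sqrt w\Big)\frac{dw}w\ge P-\frac5{2\kappa}.$$
Finally $|\beta|\le2P$ by (8), so (9) gives
$$\liminf_{w\to0}q\ge\left(\sqrt{1-\kappa}-\kappa/2\right)^2>1-2\kappa.$$
Scale invariance makes $R$ independent of the ray. ∎

## IV. Construction and Properties of the Cascade

### A. The axis profile

For $j\ge1$ let $\kappa_j=1/(j+4)$, and take $\omega_j,P_j,R_j$ from Lemma 3. Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

Episode $n$ occupies $-a_n\le t\le-a_{n+1}$, where $a_1=1$. If it has *type* $j$, we set $\sigma=a_n/T_j$ and $a_{n+1}=\delta_j\sigma$, and define
$$f(t)=\chi\Big(\frac{|t|}{a_{n+1}}\Big)\Big[1-\chi\Big(\frac{2|t|}{a_n}\Big)\Big]P_j\Big[\Big(1+\frac{|t|}\sigma\Big)^{i\omega_j}-1\Big].\tag{10}$$
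The constants $\delta_j<\frac18$ and $T_j>8$ will be fixed in Lemma 4. The logarithmic length of the episode is $\Lambda_j=\ln(T_j/\delta_j)$.

We use finitely many episodes of type 1, then finitely many of type 2, and so on. Those of type $j$ fill $b_{j+1}\le|t|\le b_j$. Let $j(\ell)$ be the type for $\ell\in(b_{j+1},b_j]$, and put $j(\ell)=1$ for $\ell>1$. Outside $(-1,0)$ set $f=0$.

Let $f_N$ consist of the episodes $n<N$ only. It is smooth on the whole line, so Lemma 1 gives a global solution, which is Minkowski space for $u\ge-a_N$. We estimate these solutions for $u\ge-2$, uniformly in $N$.

In (10), each $|t|^k|f^{(k)}(t)|$ has a bound depending only on $j$ and $k$, **not on $\delta_j$, $T_j$ or $a_n$**. Apply Lemma 1 on $[2v,v]$ for $v<0$, after rescaling. We obtain constants $c_j\ge1$ and $c_{j,k}$, nondecreasing in $j$ and with the same independence. With $j=j(|v|)$, they satisfy at the point $(2v,v)$
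$$\begin{gathered}J_++2J_-\le c_j|v|^{-1/2},\qquad \int_0^rA\,d\sqrt r\le c_j|v|^{1/2},\\ \ln G\le c_j,\qquad |D_+^kh|\le c_{j,k}.\end{gathered}\tag{11}$$
Put $K_j=3c_{j+1}+1$.

Lemma 4 will fix $\delta_j$ and $T_j$ in terms of $\kappa_j,R_j,K_j$ alone. After that, we repeat type $j-1$ so often that, for each $j\ge2$,
$$c_j\sqrt{b_j}\le2^{-j}\sqrt{b_{j-1}},\qquad K_j,\ \Lambda_j,\ \max_{k\le j}c_{j,k}\le\sqrt{\ln(1/b_j)}.\tag{12}$$
In particular $K_{j(\ell)}$ and $\Lambda_{j(\ell)}$ are at most $L(\ell)=C\sqrt{\ln(e+1/\ell)}$. The function $L$ decreases, while $\sqrt\ell\,L(\ell)$ increases.

### B. Bounds on each cone

Let $\mathcal D=\{u\le\min(2v,0)\}$. Its boundary consists of the line $\Gamma=\{u=2v<0\}$ and the flat cone $u=0$, on which $r=v/2$ and $A=1$. By (11) and (12), the flux through the part $|v|\le\ell$ of $\Gamma$ is at most
$$\int_0^\ell c_{j(s)}s^{-1/2}ds\le\left(2c_{j(\ell)+1}+1\right)\sqrt\ell.\tag{13}$$

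Fix $u<0\le v$ and write $K=K_{j(|u|)}$. Apply Lemma 2 to $\mathcal D\cap\{u'\ge u,\ v'\le v\}$, and add the segment of the cone $u$ between the axis and $\Gamma$. Since $A\ge1+4Z$ and $B\ge1$, we find
$$2\left(\sqrt r-\sqrt{v/2}\right)+4\int_0^rZ\,d\sqrt r\le K\sqrt{|u|}.$$
Both terms on the left are nonnegative, and $r$ increases with $v$. Together with (7), this gives on the whole cone $u$
$$\int_0^\infty Z\,d\sqrt r\le\frac K4\sqrt{|u|},\qquad r\le\max(v,0)+K^2|u|,\qquad S\le\frac K2\sqrt{\frac{|u|}r}.\tag{14}$$
In $\mathcal D$ we have $r\ge|u|/4$, and hence $S\le K$.

### C. The redshift in one episode

**Lemma 4.** *The constants $\delta_j,T_j$ can be chosen so that the following holds in every episode $n<N$ of type $j$. Along each ingoing ray with $|v|\le a_{n+1}/2$, between $u=-a_{n+1}$ and $u=-a_n$,*
$$\int q\,d\rho\ge(1-4\kappa_j)\Lambda_j,\qquad\int(1-q)\,d\rho\ge\ln(8K_j^2).\tag{15}$$

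*Proof.* Drop the index $j$ and write $a'=a_{n+1}=\delta\sigma$. Consider the strip $|v|\le2a'$, which contains the ingoing rays of all smaller episodes.

On its inner edge $v=-2a'$, for $u\ge-a_n/2$, the solution depends only on the part of (10) where the cutoffs equal 1. There it is the solution of Lemma 3, up to a time translation, a constant phase and an additive constant. So the values $q_0,\alpha_0$ on this edge obey
$$q_0\le1-\kappa,\qquad|\alpha_0|\le2,\qquad q_0\ge1-2\kappa\ \text{ for }|u|\ge2R\sigma.\tag{16}$$
We show that the strip becomes thin and then stays thin.

*The strip becomes thin.* Take $4\delta\le\eta\le1$. Let $r_-\le r_+$ be the radii of the two edges on the cone $u=-\eta\sigma$, so that $r_-\ge\eta\sigma/4$. Since $|f(t)|\le|t|/\sigma$ in this episode, (8) gives $B\le e^{4\eta^2}$ on the inner edge up to this cone.

Apply Lemma 2 to the part of the strip in $\mathcal D$ with $u\ge-\eta\sigma$. Using (13),
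$$\int_{r_-}^{r_+}A\,d\sqrt r+\left(\sqrt{r_+}-\sqrt{a'}\right)\le e^{4\eta^2}\sqrt{r_-}+K\sqrt{2a'}+\sqrt{a'}.$$
The fluxes through the two edges nearly cancel. As $K\ge4$, we get
$$\int_{r_-}^{r_+}A\,d\rho\le2\left(e^{4\eta^2}-1\right)+8K\sqrt{\delta/\eta}.$$
Also $|\beta|^2\le2Z+2S\le(1+2K)A$. Choosing first $\eta$ and then $\delta$ small, we can therefore arrange that
$$E(u)=\int_{-2a'}^{2a'}\left(18/\kappa+|\beta|^2\right)\rho_v\,dv$$
is less than $\kappa/6$ at $u=-\eta\sigma$.

*The strip stays thin.* Suppose that $E(u)\le\kappa/6$, with $u\ge-a_n/2$. Integrating (2c) and (3) across the strip gives
$$|q-q_0|\le3E\le\kappa/2,\qquad|\alpha|\le3.$$
In particular $q\le1-\kappa/2$. By (3),
$$\begin{aligned}D_-\left[(18/\kappa+|\beta|^2)\rho_v\right]&=\left[\tfrac{18}\kappa(q-1)-(1+q)|\beta|^2-2\,\mathrm{Re}\,\beta^*\alpha\right]\rho_v\\&\le-(|\beta|-3)^2\rho_v\le0.\end{aligned}$$
So $E$ cannot increase toward the past, and $E<\kappa/6$ persists back to $u=-a_n/2$. With (16), throughout the strip,
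$$1-3\kappa\le q\le1-\kappa/2\qquad\text{for }2R\sigma\le|u|\le a_n/2.$$

*Choice of $T$.* Take $T>4R$. Along a ray with $|v|\le a'/2$, this range of $u$ has $\rho$-length at least $\ln[T/(24RK^2)]$, by (14) and $r\ge(v-u)/2$. The rest of the episode has $\rho$-length at most $\ln(12RK^2/\delta)+\ln(16K^2)$, and there $0\le q\le e^K$. These last bounds do not involve $T$. Both inequalities in (15) follow for large $T$. ∎

### D. Smoothness of the data

Call a quantity *tame* if, for every $\epsilon>0$, it is bounded in $\mathcal D$ by $C_\epsilon(1+r^{-\epsilon})$, uniformly in $N$. Sums and products of tame quantities are tame. By (14), $S\le CL(r)$ in $\mathcal D$, so $q$ and $\phi$ are tame.

Take two points of $\mathcal D$ on one ingoing ray, with $u_2<u_1\le-a_N$. We claim that
$$\exp\int_{\rho_1}^{\rho_2}(1-q)\,d\rho\le C_\epsilon\left(1+r_1^{-\epsilon}\right).\tag{17}$$

To prove this, put $s_i=\max(|u_i|,2|v|)$. By (14), $s_i/4\le r_i\le CL(s_i)^2s_i$. Lemma 4 applies to every episode with $[a_{n+1},a_n]\subset[s_1,s_2]$. These episodes cover $[s_1,s_2]$, apart from end pieces of total logarithmic length at most $CL(s_1)$. Since $q\ge0$ on the end pieces,
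$$\int_{\rho_1}^{\rho_2}(1-q)\,d\rho\le\sum_n4\kappa_{j}\Lambda_{j}+CL(s_1),$$
where the sum runs over these episodes and $j$ is the type of each. Because $\kappa_j\to0$, the right side is $o(\ln(1/s_1))$ as $s_1\to0$. It is bounded when $s_1$ is bounded below. This proves (17).

Now put $h_k=D_+^kh$. Commuting (2b) with $D_+$ by means of (3), and using (2c), we get
$$D_-h_k=\left[(k+1)(1-q)-1\right]h_k+\Pi_k.\tag{18}$$
Here $\Pi_0=q\phi$. In general $\Pi_k$ is a polynomial in $q,\phi,h_0,\dots,h_{k-1}$ and their conjugates. Each of its monomials is either a multiple of some $h_i$ or has degree at least two.

Each ingoing ray enters $\mathcal D\cap\{u\le-a_N\}$ at some $\rho=\rho_0$. It does so either on $u=-a_N$, where $h_k=0$, or on $\Gamma$, where $h_k$ is tame by (11) and (12). Suppose that $h_0,\dots,h_{k-1}$ are tame, so that $\Pi_k$ is tame. Integrating (18) and using (17), we find for $\epsilon<1$
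$$|h_k(\rho)|\le C_\epsilon e^{\rho_0-\rho}\left(1+e^{-\epsilon\rho_0}\right)+C_\epsilon\int_{\rho_0}^\rho e^{\rho_1-\rho}\left(1+e^{-\epsilon\rho_1}\right)d\rho_1\le C'_\epsilon\left(1+r^{-\epsilon}\right).$$
By induction, every $h_k$ is tame.

Fix $u_*<0$ and consider $u\le u_*$. Outside $\mathcal D$ the solution does not depend on $N$ once $N$ is large. Inside $\mathcal D$ we have $r\ge|u_*|/4$ and $D_+=r\partial_r$. Thus all $r$-derivatives of $h$ are bounded uniformly in $N$. By (5), so are all mixed derivatives on compact sets.

A subsequence therefore converges in $C^\infty_{\rm loc}$ on $\{-2\le u<0,\ r\ge0\}$. The limit is a smooth solution with axis profile $f$, and it inherits the bounds above. In particular $q$ is finite, so $2m<r$. On the initial cone $h$ vanishes for $r\le\frac12$.

### E. The endstate

We return to the solutions $f_N$. Write $X\lesssim Y$ if $X\le C_\epsilon|u|^{-\epsilon}Y$ for every $\epsilon>0$, uniformly in $N$.

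*Bondi time.* Let $G_\infty(u)=G(u,\infty)$. By (11) and (14),
$$\ln G_\infty\le c_{j(|u|)+1}+2\int_{r\ge|u|/4}(Z+S)\,d\rho\le7K\le7L(|u|).$$
Hence $1\le G_\infty\lesssim1$, and the Bondi time $U=-\int_u^0G_\infty\,du$ is finite, with $|u|\le|U|\lesssim|u|$.

Since $2|r_u|\le G_\infty$, an ingoing ray loses radius $\lesssim|u|$ between the cones $u$ and $0$. By Raychaudhuri's equation, its affine length is at most this loss, if $dr/ds=-1$ initially. This bound is uniform out to infinity, which is the incompleteness of null infinity in the sense of [12].

*Mass.* For $v\ge|u|$, integrate (2b) from $u=0$. Along the way $q|\phi|\lesssim1$, and the $\rho$-length is $\lesssim|u|/v$. Since also $r\lesssim v$, we get $|h|\lesssim|u|/r$. For $v\le|u|$ we have $r\lesssim|u|$, and the first bound in (14) applies. Together these give
$$H(u)=\int_0^\infty Z\,dr\lesssim|u|.$$
By (7), and since $2m\le r\ln(1+q)$,
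$$2m\le H,\qquad r|\phi|^2\le H,\qquad0\le\ln(G_\infty/G)\le4H/r.\tag{19}$$
The last bound shows that $G_\infty$ converges as $N\to\infty$. Then $U(u)$ converges uniformly, by dominated convergence. All these estimates pass to the limit, and this proves part 3.

*Decay.* For large $r$, (19) gives $q=O(r^{-1})$ and $\phi=O(r^{-1/2})$, uniformly in $u$. Distant rays have $\rho$-length $O(r^{-1})$, so (2b) gives $h=O(r^{-5/2})$. Then $r\phi=\int h\,dr$ is bounded. Induction in (18) now gives $\Pi_k=O(r^{-2})$ and $h_k=O(r^{-3})$. This completes part 1.

*Flatness.* With $\hat G=G/G_\infty$, the metric is
$$ds^2=-(1-2m/r)\,\hat G^2\,dU^2-2\hat G\,dU\,dr+r^2d\Omega^2 .$$
By (19), as $U\to0$ we have $\hat G\to1$, $m\to0$ and $\phi\to0$. The convergence is uniform in $N$ and in $r\ge r_0$, for any $r_0>0$. Every solution $f_N$ is exactly flat for $U\ge0$. With the convergence already shown for $U<0$, this proves part 4.

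*The singular point.* On the axis the scalar curvature is $-2|f'|^2$. At $t=-\sigma$ in an episode of type $j$ it equals $-(1-\kappa_j)/(2t^2)$, so it is unbounded. The rays $v=0$ converge to an ingoing ray with $|u|/2\le r\le K^2|u|$, which ends at the singularity.

To see that no other ray does, consider the rays $|v|\le a_{n+1}/2$. By (14), their $\rho$-width on $u=-a_{n+1}$ is at most $\ln(8K^2)$. By (3) and the second inequality in (15), each episode divides $\rho_v$ by at least $8K^2$, with $K$ the constant of that episode. Their width on $u=-1$ is therefore at most $8^{1-n}$.

Now take any ray of the limit solution with $r\to0$ as $u\to0$. Let $v_N$ label the ray of the solution $f_N$ that starts from the same point of $u=-1$. The inequalities $u\le v_N\le u+2r$ force $v_N\to0$. Any two such rays are thus within $8^{1-n}$ of each other on $u=-1$, for every $n$, and so they coincide. This proves part 2 and the Theorem. ∎

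## V. Discussion and Outlook

The spacetime has the three regions described in [2]. A smooth interior collapses to one point. An exterior region carries the whole mass away in finite Bondi time. The inside of the future light cone is flat. Evolution across that cone is not fixed by the data, but part 4 gives a reason to choose the flat continuation: it is a limit of regular evolutions.

The complex phase has a definite role. It keeps $\phi$ bounded through an arbitrarily long episode while $q$ stays close to 1. The cost of joining episodes is then independent of their length. The real solutions of [6] have $\phi\propto\ln|t|$ on the axis, and the argument does not apply to them as it stands.

The solution is not exactly self-similar, and we have not proved the existence of the particular self-similar solution computed in [2]. Only continuity is established across the future cone. Nothing is claimed about stability, so the result does not conflict with cosmic censorship for generic data [12]. The data are limits of data that disperse. Whether they are also limits of smooth data that form black holes is not settled here.

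## Appendix A

We prove Lemma 1. Put $\lambda=r_v$, $Q=q|r_u|/r$ and $s=v-u$. Equations (2a–c) and (4) are equivalent to
$$r=\int_u^v\lambda\,dv',\qquad r\phi=\int_u^v\lambda h\,dv',\qquad G=\exp\int_u^v\frac{|\beta|^2}r\lambda\,dv',$$
$$Q=\frac1{2r^2}\int_u^vG|\beta|^2\lambda\,dv',$$
$$\lambda=\frac12+\int_u^vQ\lambda\,du',\qquad h=f(v)+\int_u^vQ(\phi-h)\,du'.$$

*Near the axis.* Work on a unit triangle in $C^k$, $k\ge1$. Averaging over $[u,v]$ is bounded in this norm. If $F_1,F_2\in C^k$ vanish on the axis, then $F_1F_2/s\in C^k$, with a bilinear bound. This holds because $F_i/s\in C^{k-1}$ and $s\,\partial^k(F_i/s)$ is continuous.

Since $\beta=h-\phi$ vanishes on the axis, $\phi$ and $Q$ depend smoothly on $(\lambda,h)\in C^k$ near $(\frac12,0)$, and $Q$ is of second order in $h$. Subtract a constant from $f$ and rescale a short interval to unit length. Then $f$ is small in $C^k$, and the last two equations define a contraction. We obtain a unique $C^k$ solution for $s\le s_0$, where $s_0$ and the bounds depend only on $k$ and the $C^k$ norm of $f$.

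*Away from the axis.* For $s\ge s_0$, the unknowns $r,r_u,r_v,q,\phi,h$ obey a semilinear system of transport equations in $u$ and $v$. Its solution is unique and as smooth as its data. It continues as long as these unknowns and $1/r$ stay bounded.

On a compact triangle they do. We have $r\ge s_0/2$, and (8) bounds $q,\phi,h$. Lemma 2, integrated from the line $s=s_0$, bounds $r$ from above. Equation (2a) then bounds $r_u$ and $r_v$. All these bounds are uniform over bounded sets of $f$. The domain of dependence can be read from the integral equations.

*The remaining equations.* By (2c) and (3), the quantity $\Xi=D_-\ln(1+q)-|\alpha|^2+q$ obeys $D_+\Xi=-2q\,\Xi$. It vanishes on the axis, so (2d) holds everywhere. The angular Einstein equation follows from the Bianchi identity.

Finally, $f$ determines the Taylor series of the solution at the axis, and the equations are invariant under $u\leftrightarrow v$, $r\to-r$. The series of $r$ is therefore odd in $s$, while those of $\phi$ and $(1+q)r_ur_v$ are even. With (4), this makes the metric and field smooth at the axis in Cartesian coordinates. ∎
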